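\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Boundedness of extremal solutions]{A short proof of the boundedness of extremal solutions with nondecreasing nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The extremal solution of the Gelfand problem in a bounded $C^3$ domain of dimension $N\le 9$ is known to be bounded under convexity conditions on the nonlinearity $f$. Cabr\'e, Figalli, Ros-Oton, and Serra proved this when $f$ is convex, and Kumagai proved it when some power $f^m$ is convex.

We give a short, self-contained proof of Kumagai's theorem, which also shows that no convexity condition is needed. The Cauchy--Schwarz inequality for the second variation, applied to two explicit functions, gives a Morrey estimate for the full gradient, in the interior and at the boundary at once. No compactness argument, Liouville theorem, Hessian estimate, or iteration is used.
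\end{abstract}
\keywords{Gelfand problem, Extremal solution, Stable solution, Boundary regularity}
\subjclass[2020]{35J61, 35B65, 35B35}

\maketitle
\raggedbottom

\section{Introduction}
Throughout the paper, $\Omega\subset\mathbb{R}^N$ is a bounded $C^3$ domain with outer unit normal $\nu$, and $f:\mathbb{R}\to\mathbb{R}$ is positive, nondecreasing, and locally Lipschitz. We call $f$ superlinear if $f(t)/t\to\infty$ as $t\to\infty$. Our subject is the Gelfand problem
\begin{equation}
\label{gelfand}
\left\{
\begin{alignedat}{2}
-\Delta u&=\lambda f(u)&\quad&\text{in }\Omega,\\
u&>0&&\text{in }\Omega,\\
u&=0&&\text{on }\partial\Omega,
\end{alignedat}
\right.
\end{equation}
with $\lambda>0$. A solution $u\in C^2(\overline\Omega)$ is called stable when
\[
\int_\Omega\lambda f'(u)\xi^2\,dx\le\int_\Omega|\nabla\xi|^2\,dx\qquad\text{for all }\xi\in W^{1,2}_0(\Omega).
\]
Here $f'(u)$ is well defined. Indeed, $\Delta u<0$ forces $\nabla u\neq0$ a.e., so the preimage under $u$ of a null set is null. Hence $f$ is differentiable at $u(x)$ for a.e.\ $x$, and $\nabla(f(u))=f'(u)\nabla u$ with $0\le f'(u)\in L^\infty(\Omega)$.

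The extremal solution is defined through the following classical result.

\begin{theorem}[see \cite{B,BV,Dup}]
\label{classical}
If $f$ is superlinear, there is $\lambda^*\in(0,\infty)$ such that \eqref{gelfand} has no classical solution for $\lambda>\lambda^*$, and has a minimal solution $u_\lambda\in C^2(\overline\Omega)$ for $0<\lambda<\lambda^*$. The solutions $u_\lambda$ are stable and increase with $\lambda$.\footnote{Stability is usually proved for $f\in C^1$. For locally Lipschitz $f$, minimize the energy associated with the truncated nonlinearity $\lambda f(\min\{t_+,u_\lambda(x)\})$. A minimizer lies between $0$ and $u_\lambda$ by the maximum principle, so it solves \eqref{gelfand} and equals $u_\lambda$. Now compare with $u_\lambda-s|\xi|$, where $\xi\in C_0^\infty(\Omega)$, and expand to second order as $s\downarrow0$ by dominated convergence.} Their pointwise limit $u^*$ as $\lambda\uparrow\lambda^*$ is the extremal solution.
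\end{theorem}

For $f(t)=e^t$, the function $u^*$ is unbounded in balls of dimension $N\ge10$ (Joseph and Lundgren \cite{JL}), and bounded if $N\le9$ (Crandall and Rabinowitz \cite{CR}). Brezis \cite{B} raised the question of boundedness for every convex $f$ when $N\le9$. After partial answers, among them \cite{Ned,CC,C10,Vil}, it was settled by Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS}. Their boundary estimate rests on a $W^{1,2+\gamma}$ bound, a closedness theorem for stable solutions, a Liouville theorem in a half-space, and a blow-up argument. Kumagai \cite{K} extended the closedness theorem, and with it the whole scheme, to $m$-convex nonlinearities, that is, to those for which $f^m$ is convex.

Proofs without compactness were later found by Cabr\'e \cite{Crad,Cquant}, in the interior and at flat boundaries, and by Erneta \cite{Ern} in $C^{1,1}$ domains. They go through second derivative estimates, and at the boundary they assume that $f$ is convex. Whether the hypotheses of the boundary estimate can be relaxed is listed as an open problem in \cite[3.5.5]{Csurvey}. Huang, Zhou, and Zou \cite{HZZ} have recently obtained interior estimates for all locally Lipschitz nonlinearities, and they announce a sequel on boundary regularity.

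The purpose of this paper is to replace this machinery by one computation. It uses the monotonicity of $f$ and no form of convexity.

\begin{theorem}
\label{main}
Let $\Omega\subset\mathbb{R}^N$ be a bounded $C^3$ domain with $N\le9$. For every positive, nondecreasing, locally Lipschitz, and superlinear $f$, the extremal solution of \eqref{gelfand} belongs to $L^\infty(\Omega)$.
\end{theorem}

The main theorem of \cite{K} is a special case.

\begin{corollary}[Kumagai \cite{K}]
\label{cor}
Let $\Omega\subset\mathbb{R}^N$ be a bounded $C^3$ domain with $N\le9$, and let $m\in\mathbb{N}$. For every positive, nondecreasing, $m$-convex, and superlinear $f$, the extremal solution of \eqref{gelfand} belongs to $L^\infty(\Omega)$.
\end{corollary}

We describe the argument at a flat boundary point, leaving out cut-off functions. Let $Q$ be the bilinear form of the second variation, $r=|x|$, and $2a=N-2+2\alpha$ with $\alpha>0$ small. Consider
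\[
\xi=r^{-a}\,x\cdot\nabla u,\qquad\varphi=r^{-a}u,\qquad E=\int r^{-2a}|\nabla u|^2\,dx.
\]
For $3\le N\le9$, the known formula for $Q(\xi,\xi)$ shows that the radial part of $E$ is at most $C\alpha E$. The same formula shows that $Q(\xi,\xi)$ itself is at most $C\alpha E$, and we keep this information. Next, $Q(\xi,\varphi)$ equals $2E$ up to terms containing the radial derivative, while $Q(\varphi,\varphi)\le CE$ because $f'\ge0$. The Cauchy--Schwarz inequality for $Q$ then gives $E\le C\sqrt\alpha\,E$. For small $\alpha$, this means that $E$ is controlled by the cut-off errors, which is a Morrey estimate. At an interior point, the only change is to subtract from $u$ its spherical means in the definition of $\varphi$.

Several ingredients are borrowed. The function $\xi$, its adaptation to a curved boundary by a tangent vector field, and the Pohozaev bound for the normal derivative in Section \ref{sec:apriori} come from \cite{CFRS}; for radial solutions $\xi$ goes back to \cite{CC}. Cabr\'e \cite{Crad} combined stability with the equation for $x\cdot\nabla u$ to control $u$ by its radial derivative. In the interior, \cite{HZZ} combines stability with the Riesz representation theorem to show that terms involving $f(u)$ are small, which is akin to our use of the Cauchy--Schwarz inequality. What we add is the pairing with $\varphi$, which recovers the full weighted energy in one step. Apart from Theorem \ref{classical}, we quote only three textbook facts: the regularity of the distance function, the Poincar\'e inequality on the sphere, and Morrey's growth theorem.

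\section{Two identities for the second variation}
This section expresses the second variation along a tangent vector field in terms of first derivatives of the solution. We absorb $\lambda$ into $f$ and consider a solution $u\in C^2(\overline\Omega)$ of
\begin{equation}
\label{eq}
-\Delta u=f(u)\ \text{ and }\ u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega.
\end{equation}
For $\xi,\varphi\in W^{1,2}(\Omega)$ we put
\[
Q(\xi,\varphi):=\int_\Omega\bigl(\nabla\xi\cdot\nabla\varphi-f'(u)\xi\varphi\bigr)\,dx.
\]
We write $r=|x|$, $u_i=\partial_iu$, $\varphi_i=\partial_i\varphi$, and sum over repeated indices. Given a vector field $Y=(Y^1,\dots,Y^N)$, let $S_{ij}:=\partial_iY^j+\partial_jY^i$ and
\begin{align*}
I(Y,\varphi)&:=S_{ij}u_i\varphi_j+\varphi\,\nabla u\cdot\nabla\dv Y,\\
J(Y)&:=S_{ij}(\partial_jY^k)u_iu_k-\tfrac12\dv(S_{ij}Y)\,u_iu_j+(Y\cdot\nabla u)\,\nabla u\cdot\nabla\dv Y.
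\end{align*}

\begin{proposition}
\label{identities}
Let $Y\in C^2(\overline\Omega\setminus\{0\};\mathbb{R}^N)$ and $\varphi\in C^1(\overline\Omega\setminus\{0\})$ satisfy $Y\cdot\nu=0$ and $\varphi=0$ on $\partial\Omega\setminus\{0\}$. Suppose that, for some $a<N/2$,
\begin{equation}
\label{growth}
D^kY=O(r^{1-a-k})\quad(k=0,1,2),\qquad D^k\varphi=O(r^{1-a-k})\quad(k=0,1).
\end{equation}
Then $\xi:=Y\cdot\nabla u$ and $\varphi$ belong to $W^{1,2}_0(\Omega)$, and
\begin{equation}
\label{IJ}
Q(\xi,\varphi)=\int_\Omega I(Y,\varphi)\,dx,\qquad Q(\xi,\xi)=\int_\Omega J(Y)\,dx.
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $Y$ and $\varphi$ vanish near the origin. Since $\nabla u$ is normal to $\partial\Omega$, the function $\xi\in C^1(\overline\Omega)$ vanishes on $\partial\Omega$. Differentiating \eqref{eq} in the weak sense gives $Q(u_k,\psi)=0$ for all $\psi\in W^{1,2}_0(\Omega)$. Hence
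\[
Q(\xi,\varphi)=Q(Y^ku_k,\varphi)-Q(u_k,Y^k\varphi)=\int_\Omega(\partial_iY^k)(u_k\varphi_i-u_{ik}\varphi)\,dx.
\]
Integrating the last term by parts in $x_k$ gives the first identity. We now apply this identity with $\xi$ in place of $\varphi$. As $S$ is symmetric,
\[
S_{ij}u_i\,\partial_j\xi=S_{ij}(\partial_jY^k)u_iu_k+\tfrac12S_{ij}\,Y\cdot\nabla(u_iu_j).
\]
We integrate the last term by parts. There is no boundary term because $Y\cdot\nu=0$, and the second identity follows.

In general, multiply $Y$ and $\varphi$ by $\chi(x/\varepsilon)$, where $\chi$ is smooth, vanishes near $0$, and equals $1$ for $r\ge1$. The bounds \eqref{growth} hold uniformly in $\varepsilon$. Thus $|\nabla\xi|^2$, $|\nabla\varphi|^2$, and all the integrands in \eqref{IJ} are dominated by a multiple of $r^{-2a}\in L^1(\Omega)$, and we may let $\varepsilon\to0$.
\end{proof}

\section{A weighted gradient estimate}
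We now prove the estimate on which everything rests. From here on, $u$ is extended by zero to a Lipschitz function on $\mathbb{R}^N$. Let $d$ be the signed distance to $\partial\Omega$, positive in $\Omega$. Near $\partial\Omega$ it is of class $C^3$ and $|\nabla d|=1$ (see \cite[Section 14.6]{GT}). We fix $R_0=R_0(\Omega)>0$ so small that, in $\{|d|\le R_0\}$, these properties hold and $R_0|D^2d|+R_0^2|D^3d|\le1$.

\begin{proposition}
\label{weighted}
Let $2\le N\le9$. There are $\alpha\in(0,1/4]$ and $C$, depending only on $N$, with the following property. Put $2a:=N-2+2\alpha$ and let $u\in C^2(\overline\Omega)$ be a stable solution of \eqref{eq}. Then
\begin{equation}
\label{key}
\int_{B_R(y)}|x-y|^{-2a}|\nabla u|^2\,dx\le CR^{-2a}\int_{B_R(y)}|\nabla u|^2\,dx
\end{equation}
in each of the two cases
\[
\textup{(i)}\ \ B_R(y)\subset\Omega,\qquad\qquad\textup{(ii)}\ \ y\in\partial\Omega\ \text{ and }\ R=R_0.
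\]
\end{proposition}

\begin{proof}
Replacing $u$ by $u(y+R\,\cdot)$, $f$ by $R^2f$, and $\Omega$ by $(\Omega-y)/R$, we may take $y=0$ and $R=1$. In case (ii) we then have $d(0)=0$ and $|D^2d|+|D^3d|\le1$ in $B_1$. The number $\alpha\in(0,1/4]$ will be chosen in Step 4. All constants $C$ depend only on $N$, and in particular not on $\alpha$. Set $e:=x/r$, $u_r:=e\cdot\nabla u$, and
\[
E:=\int_{B_1}r^{-2a}|\nabla u|^2\,dx,\quad P:=\int_{B_1}r^{-2a}u_r^2\,dx,\quad H:=\int_{B_1}r^{1-2a}|\nabla u|^2\,dx.
\]
These integrals are finite because $2a<N$.

\medskip
\noindent
\textbf{Step 1.} The test functions.

Let $\bar u(r)$ be the mean of $u$ over $\partial B_r$. In $B_1$ we define
\[
\begin{alignedat}{3}
X&:=x,&\qquad v&:=u-\bar u(r)&\qquad&\text{in case (i)},\\
X&:=x-(x\cdot\nabla d-d)\nabla d,&\qquad v&:=u&&\text{in case (ii)}.
\end{alignedat}
\]
In case (ii), $X\cdot\nabla d=d$, so $X$ is tangent to $\partial\Omega$. Moreover, the function $x\cdot\nabla d-d$ vanishes at $0$ and has gradient $(D^2d)x$. Hence, in both cases,
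\begin{equation}
\label{X}
|D^k(X-x)|\le Cr^{2-k}\quad\text{in }B_1\qquad(k=0,1,2).
\end{equation}

Put $G:=|\nabla v|+|v|/r$. For a.e.\ $r\in(0,1)$ we have
\begin{equation}
\label{v}
\int_{\partial B_r}\nabla u\cdot\nabla v\ge\int_{\partial B_r}\bigl(|\nabla u|^2-u_r^2\bigr),\qquad\int_{\partial B_r}G^2\le C\int_{\partial B_r}|\nabla u|^2.
\end{equation}
Indeed, in case (i), $\nabla v=\nabla u-\bar u'e$ and $\bar u'$ is the mean of $u_r$, so that
\[
\int_{\partial B_r}\nabla u\cdot\nabla v=\int_{\partial B_r}|\nabla v|^2=\int_{\partial B_r}\bigl(|\nabla u|^2-(\bar u')^2\bigr),\qquad\int_{\partial B_r}(\bar u')^2\le\int_{\partial B_r}u_r^2.
\]
The bound on $v/r$ is the Poincar\'e inequality on the sphere for functions of mean zero. In case (ii), only the bound on $v/r$ needs proof. Since $d(x)\le x\cdot\nabla d(0)+r^2/2$, the function $u$ vanishes on the cap $\{e\cdot\nabla d(0)\le-1/2\}$ of $\partial B_r$. The Poincar\'e inequality for functions vanishing on this fixed cap gives the bound.

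Fix $\zeta\in C_0^\infty(B_1)$ with $\zeta=1$ in $B_{1/2}$, and let
\[
Y:=\zeta r^{-a}X,\qquad\xi:=Y\cdot\nabla u,\qquad\varphi:=\zeta r^{-a}v.
\]
Since $u$ is Lipschitz, and $u(0)=0$ in case (ii), the function $G$ is bounded. Thus Proposition \ref{identities} applies.

We compare $Y$ and $\varphi$ with $Y_0:=r^{-a}x$ and $\varphi_0:=r^{-a}v$. By \eqref{X} and the choice of $\zeta$, in $\Omega\cap B_1$ we have
\[
\begin{alignedat}{3}
|D^kY_0|&\le Cr^{1-a-k},&\quad|D^k(Y-Y_0)|&\le Cr^{2-a-k}&\quad&(k=0,1,2),\\
|D^k\varphi_0|&\le Cr^{1-a-k}G,&\quad|D^k(\varphi-\varphi_0)|&\le Cr^{2-a-k}G&&(k=0,1).
\end{alignedat}
\]
Apart from $\nabla u$, each term of $I$ and $J$ has two factors, which together carry two derivatives. Therefore
\begin{equation}
\label{errors}
\begin{split}
|J(Y)-J(Y_0)|&\le Cr^{1-2a}|\nabla u|^2,\\
|I(Y,\varphi)-I(Y_0,\varphi_0)|&\le Cr^{1-2a}|\nabla u|\,G.
\end{split}
\end{equation}
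By \eqref{v}, the integral over $B_1$ of each right-hand side is at most $CH$. Finally, for the field $Y_0$ and its matrix $S$, direct differentiation gives
\begin{equation}
\label{model}
\begin{gathered}
S_{ij}=2\,\partial_iY_0^j=2r^{-a}(\delta_{ij}-ae_ie_j),\qquad\dv(S_{ij}Y_0)=(N-2a)r^{-a}S_{ij},\\
\nabla\dv Y_0=-a(N-a)r^{-a-1}e.
\end{gathered}
\end{equation}

\medskip
\noindent
\textbf{Step 2.} An upper bound for $Q(\xi,\xi)$ and $P$.

By \eqref{model},
\begin{align*}
r^{2a}J(Y_0)&=2|\nabla u-au_re|^2-(N-2a)\bigl(|\nabla u|^2-au_r^2\bigr)-a(N-a)u_r^2\\
&=2\alpha|\nabla u|^2-a(4-a)u_r^2.
\end{align*}
Hence \eqref{IJ} and \eqref{errors} give
\[
Q(\xi,\xi)+a(4-a)P\le2\alpha E+CH.
\]
Here the dimension enters. Since $2\le N\le9$, we have $\alpha\le a\le15/4$. On this interval $a(4-a)\ge a^2/15$, and also $a(4-a)\ge3\alpha$, as one checks at the two endpoints. Since $Q(\xi,\xi)\ge0$ by stability, we conclude that
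\begin{equation}
\label{small}
Q(\xi,\xi)+a^2P\le30\alpha E+CH,\qquad P\le\frac23E+\frac C\alpha H.
\end{equation}

\medskip
\noindent
\textbf{Step 3.} A lower bound for $Q(\xi,\varphi)$.

By \eqref{model} again,
\begin{align*}
r^{2a}I(Y_0,\varphi_0)&=2(\nabla u-au_re)\cdot\Bigl(\nabla v-a\frac vre\Bigr)-a(N-a)u_r\frac vr\\
&\ge2\nabla u\cdot\nabla v-Ca|u_r|\,G.
\end{align*}
Using \eqref{IJ}, \eqref{errors}, and both inequalities in \eqref{v}, we obtain
\begin{equation}
\label{large}
Q(\xi,\varphi)\ge2(E-P)-Ca\sqrt{PE}-CH.
\end{equation}

\medskip
\noindent
\textbf{Step 4.} The Cauchy--Schwarz inequality.

Since $f'(u)\ge0$, it follows from \eqref{v} that
\[
Q(\varphi,\varphi)\le\int_\Omega|\nabla\varphi|^2\,dx\le C\int_{B_1}r^{-2a}G^2\,dx\le CE.
\]
By stability, $Q$ is positive semidefinite on $W^{1,2}_0(\Omega)$, so
\[
Q(\xi,\varphi)^2\le Q(\xi,\xi)\,Q(\varphi,\varphi)\le CE\,Q(\xi,\xi).
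\]
We insert this into \eqref{large}, apply Young's inequality, and then use \eqref{small}:
\[
E\le P+\frac16E+C\bigl(Q(\xi,\xi)+a^2P+H\bigr)\le\Bigl(\frac56+C_1\alpha\Bigr)E+\frac{C_1}\alpha H,
\]
where $C_1\ge1$ depends only on $N$. Now choose $\alpha:=1/(12C_1)$. Then $E\le C_2H$ with $C_2=C_2(N)\ge1$. Splitting the integral $H$ at $r=\delta:=1/(2C_2)$, we get
\[
E\le\frac12E+C_2\,\delta^{-2a}\int_{B_1}|\nabla u|^2\,dx,
\]
which proves \eqref{key}.
\end{proof}

\section{An a priori estimate}
\label{sec:apriori}
It remains to turn Proposition \ref{weighted} into a pointwise bound. We use Morrey's growth theorem \cite[Theorem 7.19]{GT} in the following form. If $w$ is Lipschitz in $\mathbb{R}^N$, $0<\alpha\le1$, and $\int_{B_\rho(y)}|\nabla w|\,dx\le K\rho^{N-1+\alpha}$ for every ball $B_\rho(y)$, then
\[
[w]_\alpha:=\sup_{x\ne y}\frac{|w(x)-w(y)|}{|x-y|^\alpha}\le C(N,\alpha)K.
\]
For convex $f$, the first estimate of the next theorem is contained in \cite[Theorem 1.5]{CFRS}.

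\begin{theorem}
\label{apriori}
Let $N\le9$ and let $f$ be positive, nondecreasing, and locally Lipschitz. Let $u\in C^2(\overline\Omega)$ be a stable solution of \eqref{eq}, and put $M:=\max_{\overline\Omega}u$. Then
\[
\|u\|_{C^\alpha(\overline\Omega)}\le C\|u\|_{L^1(\Omega)}\qquad\text{and}\qquad f(M/2)\le CM,
\]
where $\alpha>0$ depends only on $N$, and $C$ depends only on $N$ and $\Omega$.
\end{theorem}

\begin{proof}
\textbf{Step 1.} $[u]_\alpha\le C\|\nabla u\|_{L^2(\Omega)}$.

For $N=1$ this holds with $\alpha=1/2$ by H\"older's inequality. For $N\ge2$, take $\alpha$ and $a$ from Proposition \ref{weighted} and set
\[
W(y):=\int_\Omega|x-y|^{-2a}|\nabla u|^2\,dx\qquad(y\in\mathbb{R}^N).
\]
Case (ii) gives $W(z)\le C\|\nabla u\|_{L^2(\Omega)}^2$ for $z\in\partial\Omega$. Given $y\notin\partial\Omega$, let $z$ be a nearest point of $\partial\Omega$ and $R:=|y-z|$. Then \eqref{key} holds, by case (i) if $y\in\Omega$ and trivially otherwise. Since $|x-z|\le2R$ in $B_R(y)$ and $|x-z|\le2|x-y|$ outside $B_R(y)$, we get $W(y)\le CW(z)$. Consequently, for every ball,
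\[
\int_{B_\rho(y)}|\nabla u|\,dx\le C\rho^{N/2+a}\,W(y)^{1/2}\le C\rho^{N-1+\alpha}\|\nabla u\|_{L^2(\Omega)},
\]
and Morrey's theorem applies.

\medskip
\noindent
\textbf{Step 2.} $\|\nabla u\|_{L^2(\Omega)}\le CM$.

Fix $Z\in C^1(\overline\Omega;\mathbb{R}^N)$ with $Z=\nu$ on $\partial\Omega$. Let $F(t):=\int_0^tf(s)\,ds$ and $L:=\frac12|\nabla u|^2-F(u)$. Equation \eqref{eq} gives the Pohozaev identity
\[
\dv\bigl((Z\cdot\nabla u)\nabla u-LZ\bigr)=(\partial_iZ^k)u_iu_k-L\dv Z.
\]
Since $f$ is positive and nondecreasing, $0\le F(u)\le uf(u)$. Moreover, $\int_\Omega uf(u)\,dx=\int_\Omega|\nabla u|^2\,dx$. Integrating the identity over $\Omega$, we therefore find
\[
\frac12\int_{\partial\Omega}|\nabla u|^2\le C\int_\Omega\bigl(|\nabla u|^2+F(u)\bigr)\,dx\le C\int_\Omega|\nabla u|^2\,dx.
\]
The claim follows, because
\[
\int_\Omega|\nabla u|^2\,dx\le M\int_\Omega f(u)\,dx=M\int_{\partial\Omega}|\nabla u|\le CM\|\nabla u\|_{L^2(\Omega)}.
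\]

\medskip
\noindent
\textbf{Step 3.} Conclusion.

Steps 1 and 2 give $[u]_\alpha\le CM$. Hence there is $\rho=\rho(N,\Omega)>0$ such that $u\ge M/2$ in the ball $B_\rho(x_0)$ about a maximum point $x_0$. In particular, this ball lies in $\Omega$ and $M\le C\|u\|_{L^1(\Omega)}$, which proves the first estimate. For the second, fix $0\le\psi\in C_0^\infty(B_\rho)$ with integral $1$. Then
\[
f(M/2)\le\int_\Omega f(u)\,\psi(x-x_0)\,dx=-\int_\Omega u\,\Delta\psi(x-x_0)\,dx\le CM.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Let $\lambda^*/2\le\lambda<\lambda^*$ and $M_\lambda:=\max_{\overline\Omega}u_\lambda$. Theorem \ref{apriori}, applied with the nonlinearity $\lambda f$, gives
\[
\frac{f(M_\lambda/2)}{M_\lambda}\le\frac{2C}{\lambda^*}.
\]
As $f$ is superlinear, $M_\lambda$ stays bounded when $\lambda\uparrow\lambda^*$. Hence $u^*\in L^\infty(\Omega)$, and Theorem \ref{main} is proved.

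If $f$ is positive and $m$-convex, then $f^m$ is positive and locally Lipschitz, and so is its $m$-th root $f$. Thus Theorem \ref{main} contains Corollary \ref{cor}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B}
Haim Brezis.
\newblock Is there failure of the inverse function theorem?
\newblock In {\em Morse theory, minimax theory and their applications to nonlinear differential equations}, pages 23--33. Int. Press, Somerville, MA, 2003.

\bibitem{BV}
Haim Brezis and Juan~Luis V\'azquez.
\newblock Blow-up solutions of some nonlinear elliptic problems.
\newblock {\em Rev. Mat. Univ. Complut. Madrid}, 10(2):443--469, 1997.

\bibitem{C10}
Xavier Cabr\'e.
\newblock Regularity of minimizers of semilinear elliptic problems up to dimension 4.
\newblock {\em Comm. Pure Appl. Math.}, 63(10):1362--1380, 2010.

\bibitem{Crad}
Xavier Cabr\'e.
\newblock Estimates controlling a function by only its radial derivative and applications to stable solutions of elliptic equations.
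\newblock arXiv:2211.13033, 2022.

\bibitem{Cquant}
Xavier Cabr\'e.
\newblock H\"older regularity of stable solutions to semilinear elliptic equations up to $\mathbb{R}^9$: full quantitative proofs.
\newblock arXiv:2205.11352, 2022.

\bibitem{Csurvey}
Xavier Cabr\'e.
\newblock Stable solutions to reaction-diffusion elliptic problems.
\newblock arXiv:2603.03161, 2026.

\bibitem{CC}
Xavier Cabr\'e and Antonio Capella.
\newblock Regularity of radial minimizers and extremal solutions of semilinear elliptic equations.
\newblock {\em J. Funct. Anal.}, 238(2):709--733, 2006.

\bibitem{CFRS}
Xavier Cabr\'e, Alessio Figalli, Xavier Ros-Oton, and Joaquim Serra.
\newblock Stable solutions to semilinear elliptic equations are smooth up to dimension 9.
\newblock {\em Acta Math.}, 224(2):187--252, 2020.

\bibitem{CR}
Michael~G. Crandall and Paul~H. Rabinowitz.
\newblock Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems.
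\newblock {\em Arch. Rational Mech. Anal.}, 58(3):207--218, 1975.

\bibitem{Dup}
Louis Dupaigne.
\newblock {\em Stable solutions of elliptic partial differential equations}.
\newblock Chapman \& Hall/CRC, Boca Raton, FL, 2011.

\bibitem{Ern}
I\~nigo~U. Erneta.
\newblock Boundary H\"older continuity of stable solutions to semilinear elliptic problems in $C^{1,1}$ domains.
\newblock arXiv:2305.07062, 2023.

\bibitem{GT}
David Gilbarg and Neil~S. Trudinger.
\newblock {\em Elliptic partial differential equations of second order}.
\newblock Classics in Mathematics. Springer-Verlag, Berlin, 2001.

\bibitem{HZZ}
Long-Han Huang, Yuxuan Zhou, and Wenming Zou.
\newblock Interior regularity for stable solutions of semilinear elliptic equations with sign-changing nonlinearities.
\newblock arXiv:2610.21641, 2026.

\bibitem{JL}
D.~D. Joseph and T.~S. Lundgren.
\newblock Quasilinear Dirichlet problems driven by positive sources.
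\newblock {\em Arch. Rational Mech. Anal.}, 49:241--269, 1972/73.

\bibitem{K}
Kenta Kumagai.
\newblock Regularity of extremal solutions of semilinear elliptic equations with $m$-convex nonlinearities.
\newblock {\em Differential Integral Equations}, 38(3/4):175--190, 2025. arXiv:2203.15286.

\bibitem{Ned}
Gueorgui Nedev.
\newblock Regularity of the extremal solution of semilinear elliptic equations.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 330(11):997--1002, 2000.

\bibitem{Vil}
Salvador Villegas.
\newblock Boundedness of extremal solutions in dimension 4.
\newblock {\em Adv. Math.}, 235:126--133, 2013.

\end{thebibliography}
\end{document}
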